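\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,natbib}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{remark}{Remark}
\newtheorem{assumption}{Assumption}
\newcommand{\e}{\mathbb{E}}
\newcommand{\pr}{{\rm pr}}
\newcommand{\Pn}{\mathbb{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\K}{\mathcal{K}}

\begin{document}
\title{The price of outcome-independent matching\\ for causal inference}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Matching and weighting methods decide how much each unit counts before any outcome is seen. We determine what this principle costs. Suppose that the propensity score and the outcome regression lie in classes with metric entropies $H_\pi$ and $H_\mu$, and that the weights may depend on $m$ of the $n$ outcomes. We show that the worst-case minimax error for the average treatment effect on the treated is $n^{-1/2}$ plus the area of the region
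\[
\{(a,b)\in(0,1)^2:\ \max(na^2,mb^2)\le \min(H_\pi(a),H_\mu(b))\}.
\]
The formula holds for arbitrary entropy functions. It is exact up to constants when $m\ge\log^2n$, and for every $m$ when the entropies are polynomial. With entropy exponents $p$ and $q>2$, the best outcome-independent rate is $n^{-(p+q)/(pq+2q)}$, which is slower than root-$n$ for every $p>0$. In contrast, unrestricted estimators attain the root-$n$ rate as soon as one exponent is below two. When $p<2<q$, revealing of the order of $n^{2p/(p+2)}$ outcomes is necessary and sufficient to recover that rate. The loss also occurs in sparse monotone single-index models and in random coefficient models with three or more covariates.
\end{abstract}

\section{Introduction}

A randomized trial is designed before its outcomes exist. Matching carries this protection over to observational studies: the comparison group is built from covariates and treatment indicators, so it cannot be adjusted until it gives a preferred answer \citep{RR83,Rubin08}. The resulting estimator is a weighted sum of outcomes whose weights do not depend on the outcomes. The same is true of subclassification, inverse probability weighting and covariate balancing. It remains true after bias correction by a prespecified linear, series or kernel regression.

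Much is known about individual methods of this kind. \cite{AI06,AI16} found that matching with a fixed number of neighbors is inefficient, and that matching on several covariates can have a dominant bias. Root-$n$ consistency or efficiency has been obtained under smoothness conditions by \cite{HIR03}, \cite{AI11}, \cite{Kallus20}, \cite{LDH23}, \cite{HM24} and \cite{HD26}, among others. \cite{LQ22} matched on the isotonic estimate of a monotone single-index propensity score, which removes the need to choose the number of matches. Their estimator is efficient when the outcome depends on the same index as the treatment. They concluded that, in general, an efficient method must take account of the outcome regression as well as the propensity score.

That conclusion rests on the variances of particular estimators, and it leaves open what the best outcome-independent method can do. The evidence points both ways. For a convex outcome class, linear estimators are nearly minimax conditionally on the covariates and treatments \citep{Donoho94,AK21}, but a conditional analysis makes no use of the propensity score. In high dimensions, \cite{AIW18} supplement balancing weights with a lasso fit to the outcomes, because the bias bound for their weights alone is too large. Between these positions are designs that reveal the outcomes of a pilot sample \citep{HRS09,AGB20}. Two questions arise. How much accuracy is lost by ignoring the outcomes when the weights are chosen? How many outcomes must be revealed to recover it?

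In this paper, we answer both questions for models described by metric entropy. A single formula gives the worst-case minimax error for every number $m$ of revealed outcomes. At $m=0$, it shows that outcome-independent methods lack the rate double robustness of debiased machine learning \citep{DML18}. If the entropy exponent of the outcome class exceeds two, then a propensity score that is estimable at any polynomial rate short of $n^{-1/2}$ does not guarantee a root-$n$ weighting estimator. At $m=n$, the formula gives the minimax rate over all estimators, which can be polynomially faster than the product of the two nuisance rates. In between, it gives the smallest sufficient pilot sample. We also exhibit the loss in two extensions of the model of \cite{LQ22}.

We are not aware of earlier lower bounds that separate outcome-independent estimators from unrestricted ones, or of an earlier theory for intermediate $m$. For $m=n$ there is closely related work. \cite{Robins09} gave lower bounds for H\"older classes, and \cite{CG17} and \cite{BCNZ19} treated sparse models. The last of these papers shows that sparsity of one nuisance function can suffice for root-$n$ estimation. \cite{BKW23} and \cite{JS24} proved that the product rate is optimal when only the errors of two preliminary estimators are known, and \cite{Gu26} improved on it by using the function classes behind those estimators. Our balancing programs descend from minimax balancing \citep{Kallus20,HMZ19,HW21} and residual balancing \citep{AIW18}. Our lower bound combines a constrained risk inequality in the manner of \cite{BL96} with a low-degree projection of the likelihood ratio, a device surveyed by \cite{KWB19}. The proofs are collected in the supplementary material.

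\section{Optimal rates under outcome independence}

\subsection{Setup}

We observe $n\ge3$ independent copies $(X_i,D_i,Y_i)$ of $(X,D,Y)$. Here $X$ is a covariate in an arbitrary measurable space, $D$ is a binary treatment, and $Y=DY(1)+(1-D)Y(0)$. The target is the average treatment effect on the treated,
\[
\tau=\e\{Y(1)-Y(0)\mid D=1\}.
\]
Write $\pi(x)=\pr(D=1\mid X=x)$, $\mu_0(x)=\e\{Y(0)\mid X=x\}$ and $\eta=\pr(D=1)$. Fix $c_0\in(0,1/2)$. Let $\Pi$ be a class of functions with values in $[c_0,1-c_0]$, and let $\M$ be a class with values in $[-1,1]$. Both are taken to be pointwise separable, so that measurability causes no difficulty.

\begin{assumption}\label{a:model}
$D\perp(Y(0),Y(1))\mid X$, both potential outcomes lie in $[-1,1]$, $\pi\in\Pi$ and $\mu_0\in\M$.
\end{assumption}

Assumption \ref{a:model} does not restrict the distribution of $X$ or the regression of $Y(1)$ on $X$. A $u$-net of a class is a set of functions, not necessarily in the class, that comes within distance $u$ of every member. Let $H_\pi,H_\mu:(0,\infty)\to[1,\infty]$ be nonincreasing functions equal to one on $[1,\infty)$.

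\begin{assumption}\label{a:entropy}
For every finitely supported probability measure $Q$ and every $u>0$, the classes $\Pi$ and $\M$ have $u$-nets in $L_2(Q)$ with at most $\exp\{H_\pi(u)\}$ and $\exp\{H_\mu(u)\}$ elements, respectively.
\end{assumption}

This is the usual uniform entropy condition. The classes need not be convex, and they and their entropy bounds may depend on $n$. Taking $H_\mu=\infty$ on $(0,1)$ leaves the outcome regression unrestricted.

For $0\le m\le n$, let $\mathcal T_m$ be the set of estimators
\begin{equation}\label{eq:class}
\hat\tau=W_0+\sum_{i>m}W_iY_i,
\end{equation}
where the real numbers $W_0,W_{m+1},\ldots,W_n$ are arbitrary functions of all the pairs $(X_i,D_i)$, the outcomes $Y_1,\ldots,Y_m$, and independent random numbers. We call the members of $\mathcal T_0$ \emph{outcome-independent}. They include all the methods in the first paragraph of the paper, however the propensity score is fitted. The set $\mathcal T_n$ contains every estimator. Define
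\[
R_{n,m}(\Pi,\M)=\inf_{\hat\tau\in\mathcal T_m}\ \sup\ \{\e(\hat\tau-\tau)^2\}^{1/2},
\]
where the supremum is over all distributions satisfying Assumption \ref{a:model}. The estimator may use full knowledge of $\Pi$ and $\M$.

\subsection{The minimax error}

Let $A_{n,m}$ be the area of
\begin{equation}\label{eq:region}
\mathcal A_{n,m}=\big\{(a,b)\in(0,1)^2:\ \max(na^2,mb^2)\le\min\{H_\pi(a),H_\mu(b)\}\big\},
\end{equation}
and let $e_{n,m}=16\log n/\{n\max(m,\log n)\}^{1/2}$.

\begin{theorem}\label{t:main}
There are constants $c,C>0$, depending only on $c_0$, such that the following results hold for all $H_\pi$, $H_\mu$, $n\ge3$ and $0\le m\le n$.
\begin{enumerate}
\item[(1)] Every pair $(\Pi,\M)$ satisfying Assumption \ref{a:entropy} has
\[
R_{n,m}(\Pi,\M)\le C\,(n^{-1/2}+A_{n,m}).
\]
\item[(2)] Some pair $(\Pi,\M)$ satisfying Assumption \ref{a:entropy} has
\[
R_{n,m}(\Pi,\M)\ge c\,\{n^{-1/2}+(A_{n,m}-e_{n,m})_+\},
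\]
even if $X$ is known to be uniform on $[0,1]$.
\end{enumerate}
\end{theorem}

The two bounds agree up to constants if $m\ge\log^2n$, if $A_{n,m}\ge2e_{n,m}$, or if $A_{n,m}=O(n^{-1/2})$. In the remaining case they differ by a factor of order at most $(\log n)^{1/2}$.

The region \eqref{eq:region} has a simple meaning. Consider a feature of $X$ that moves the propensity score by $a$ and the outcome by $b$, and so creates a bias of order $ab$. The model leaves room for about $\exp[\min\{H_\pi(a),H_\mu(b)\}]$ such features. The treatments carry information of order $na^2$ about which one is present, and the revealed outcomes carry information of order $mb^2$. The region consists of the pairs $(a,b)$ for which neither source is enough to locate the feature.

Let $R^*_{n,m}$ be the supremum of $R_{n,m}(\Pi,\M)$ over the pairs satisfying Assumption \ref{a:entropy}. In the next result, $q=\infty$ stands for an unrestricted outcome regression, and the exponents are then read as limits.

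\begin{corollary}\label{c:power}
Suppose that $H_\pi(u)\asymp u^{-p}$ and $H_\mu(u)\asymp u^{-q}$ on $(0,1)$, where $0<p<\infty$ and $0<q\le\infty$. Then $R^*_{n,m}\asymp n^{-1/2}+A_{n,m}$ uniformly in $m$. In particular:
\begin{enumerate}
\item[(1)] For outcome-independent estimators,
\[
R^*_{n,0}\asymp
\begin{cases}
n^{-1/2},&q<2,\\
n^{-1/2}\log n,&q=2,\\
n^{-(p+q)/(pq+2q)},&q>2.
\end{cases}
\]
\item[(2)] For unrestricted estimators,
\[
R^*_{n,n}\asymp
\begin{cases}
n^{-1/2},&\min(p,q)<2\ \text{ or }\ p=q=2,\\
n^{-1/2}\log n,&\min(p,q)=2<\max(p,q),\\
n^{-(p+q)/\{pq+2\min(p,q)\}},&\min(p,q)>2.
\end{cases}
\]
\item[(3)] If $p<2<q$ and $L=n^{p/(p+2)}$, then
\[
R^*_{n,m}\asymp n^{-1/2}\{1+\min(L^{1/2-1/q},\,L m^{-1/2})\}.
\]
Hence $R^*_{n,m}=O(n^{-1/2})$ if and only if $m\gtrsim n^{2p/(p+2)}$.
\end{enumerate}
\end{corollary}

Outcome independence therefore costs a power of $n$ exactly when $q>\max(p,2)$. This is the situation in which propensity score methods are most attractive, since treatment assignment is simpler than the outcome. For example, if $p=1$ and $q=3$, the product of the nuisance rates is $n^{-8/15}=o(n^{-1/2})$, whereas the best outcome-independent rate is $n^{-4/9}$. If $q=\infty$, the best outcome-independent rate is $n^{-1/(p+2)}$, which is merely the rate for estimating the propensity score itself.

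\begin{remark}\label{r:fixed}
For finite $p$ and $q$, the lower bounds in Corollary \ref{c:power} hold for one pair of classes that does not depend on $n$ or $m$ and has entropies $O(u^{-p})$ and $O(u^{-q})$. They do not hold for every such pair, because further structure, such as good approximation by linear spaces, can permit faster rates. Section \ref{s:app} gives two familiar models in which the loss does occur.
\end{remark}

\section{Estimation with $m$ revealed outcomes}\label{s:est}

We now construct estimators that attain the upper bound. Define
\[
\delta=\sup\{a\in(0,1):na^2\le H_\pi(a)\},\qquad
\varepsilon=\sup\{b\in(0,1):mb^2\le H_\mu(b)\}.
\]
These are the rates at which $\pi$ can be estimated from $n$ treatments and $\mu_0$ from $m$ outcomes. The region \eqref{eq:region} lies in the rectangle $[0,\delta]\times[0,\varepsilon]$, whose area is the usual product rate.

Let $\Pn_n$ denote the sample average, $Q$ the empirical distribution of all $n$ covariates, and $\|\cdot\|_n$ the norm of $L_2(Q)$. All nets below are those of Assumption \ref{a:entropy}, chosen as functions of $Q$ alone. We truncate their elements to $[c_0,1-c_0]$ or $[-1,1]$, and use the nets $\{1/2\}$ and $\{0\}$ at radii of one or more. Let $\hat\pi$ minimize $\Pn_n\{D-f(X)\}^2$ over the $2\delta$-net of $\Pi$. Write
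\[
\omega=\frac{\pi}{1-\pi},\qquad \hat\omega=\frac{\hat\pi}{1-\hat\pi},\qquad \xi=D-(1-D)\omega(X).
\]

Both estimators balance a finite family of test functions, built from a class $\mathcal C$ and two numbers $r$ and $\gamma$. Put $u_k=2^{1-k}r$, let $\N_k$ be the $u_k$-net of $\mathcal C$, and let $K$ be the smallest $k\ge0$ with $u_k\gamma\le2A_{n,m}$. The family $\G_0$ consists of the constant function $u_0$ and the nonzero differences of elements of $\N_0$, each rescaled to have norm $u_0$. For $1\le k\le K$, let
\[
\G_k=\{f-f':\ f\in\N_k,\ f'\in\N_{k-1},\ \|f-f'\|_n\le3u_k\}.
\]

\subsection{When $m\varepsilon^2\le n\delta^2$}\label{s:one}

This case includes $m=0$. Take $\mathcal C=\M$, $r=\varepsilon$ and $\gamma=\delta$. Let $\hat w$ minimize
\begin{equation}\label{eq:prog1}
I(w)+u_K\|w-\hat\omega\|_n,\qquad
I(w)=\sum_{k=0}^K\max_{g\in\G_k}\big|\Pn_n[\{D-(1-D)w\}g]\big|,
\end{equation}
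over $w\in[c_0/2,1/c_0]^n$. The first term balances the outcome class down to resolution $u_K$, and the second leaves the finer detail to the propensity score. Let $\hat\mu$ minimize $\sum_{i\le m}(1-D_i)\{Y_i-f(X_i)\}^2$ over $f\in\N_0$. Set $S=\{1,\ldots,n\}$ and
\[
T=\Pn_n[\{D-(1-D)\hat w\}(Y-\hat\mu)].
\]

\subsection{When $m\varepsilon^2>n\delta^2$}\label{s:two}

Here the two classes exchange roles. Take $\mathcal C=\{c_0^2f/(1-f):f\in\Pi\}$, $r=\delta$ and $\gamma=\varepsilon$. The map $f\mapsto c_0^2f/(1-f)$ is a contraction, and we use the images of the nets of $\Pi$ as nets of $\mathcal C$. Let $S_0$ consist of the first $\min(m,\lfloor n/2\rfloor)$ units and $S$ of the others, with averages $\Pn_{S_0}$ and $\Pn_S$.

Write $V=(1-D)Y$ and $\nu=(1-\pi)\mu_0$, so that $\e(V\mid X)=\nu(X)$. Let $\tilde\nu$ be the least squares fit of $V$, computed on $S_0$, over the products $(1-f)f'$ with $f$ in the $2\delta$-net of $\Pi$ and $f'$ in the $2\varepsilon$-net of $\M$. Let $[g]_k$ be $g$ truncated at $\pm u_k\{m/H_\pi(u_k)\}^{1/2}$. Let $\hat v$ minimize
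\begin{equation}\label{eq:prog2}
I(v)+u_K\|v-\tilde\nu\|_n,\qquad
I(v)=\sum_{k=0}^K\max_{g\in\G_k}\big|\Pn_S(vg)-\Pn_{S_0}(V[g]_k)\big|,
\end{equation}
over $v\in[-1,1]^n$. The vector $\hat v$ need not be a good estimate of $\nu$. It only has to reproduce the inner products of $\nu$ with the possible errors of $\hat\omega$. Set
\[
T=\Pn_S\left\{DY-\hat\omega V-\frac{\hat v\,(D-\hat\pi)}{(1-\hat\pi)^2}\right\}.
\]

\subsection{Risk and efficiency}

In both cases our estimator is $\hat\tau=T/\max(\Pn_SD,\,c_0/2)$, which belongs to $\mathcal T_m$. Let
\[
\sigma_\tau^2=\eta^{-2}\,\e\big([\xi\{Y-\mu_0(X)\}-\tau D]^2\big)
\]
be the efficiency bound of \cite{Hahn98} for an unknown propensity score.

\begin{theorem}\label{t:upper}
Suppose that Assumptions \ref{a:model} and \ref{a:entropy} hold, and let $T^\circ=\Pn_S\{\xi(Y-\mu_0)\}$.
\begin{enumerate}
\item[(1)] For a constant $C$ depending only on $c_0$,
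\[
\{\e(T-T^\circ)^2\}^{1/2}\le C(A_{n,m}+\gamma n^{-1/2}),
\]
and $\hat\tau$ attains the bound of Theorem \ref{t:main}(1).
\item[(2)] Let the distribution be fixed, and let $H_\pi$ and $H_\mu$ be fixed and finite. If $m=o(n)$ and $\sqrt nA_{n,m}\to0$, then $\sqrt n(\hat\tau-\tau)$ converges in distribution to $N(0,\sigma_\tau^2)$.
\end{enumerate}
\end{theorem}

We always have $A_{n,m}\le m^{-1/2}\int_0^\delta H_\pi^{1/2}$. Thus, if the propensity class has a finite entropy integral, a vanishing fraction of the outcomes gives the root-$n$ rate with no model for the outcome. It gives efficiency for any finite $H_\mu$.

\begin{remark}\label{r:match}
For $m=0$, the bound is attained by a matching estimator. In this case $\hat\mu=0$. Rescaling the control weights to sum to $n_1=\sum_iD_i$ changes $T$ by at most $I(\hat w)$, because $\G_0$ contains the constant $2$. Sort both arms by $\hat\pi$, and let each treated unit in turn take one unit of weight from the next available controls. This gives nonnegative numbers $M_{ij}$ with $\sum_jM_{ij}=1$ and the estimator
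\[
\frac1{n_1}\sum_{i:D_i=1}\Big(Y_i-\sum_{j:D_j=0}M_{ij}Y_j\Big),
\]
which we set to zero if an arm is empty. It is bounded by two, and it differs from $\hat\tau$ by $O\{I(\hat w)\}$ outside an event of exponentially small probability. By \eqref{eq:basic} below, it has the same risk bound. The number of matches for each unit is determined by \eqref{eq:prog1}.
\end{remark}

When the outcome class has a finite entropy integral, efficiency requires no outcomes at all. The next result is a version of known results on minimax balancing \citep{Kallus20,HMZ19,HW21}, included to complete the picture.

\begin{prop}\label{p:donsker}
Suppose that Assumptions \ref{a:model} and \ref{a:entropy} hold for a fixed distribution and fixed entropy bounds, with $H_\pi$ finite and $\int_0^1H_\mu^{1/2}<\infty$. Take $m=0$ and replace \eqref{eq:prog1} by
\[
I^*(w)+n^{-1/2}\|w-\hat\omega\|_n,\qquad
I^*(w)=\sup_{f\in\M\cup\{1\}}\big|\Pn_n[\{D-(1-D)w\}f]\big|.
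\]
Then $\sqrt n(\hat\tau-\tau)$ converges in distribution to $N(0,\sigma_\tau^2)$.
\end{prop}

\section{Two applications}\label{s:app}

We first consider the monotone single-index model of \cite{LQ22} with many candidate covariates. Let $X\in[-1,1]^d$. Let $\Pi_s$ and $\M_s$ consist of the functions $\psi(x^\top\beta)$, where $\beta$ is a unit vector with at most $s$ nonzero entries, and $\psi$ is nondecreasing and $1$-Lipschitz with values in $[c_0,1-c_0]$ or $[-1,1]$, respectively. The links and directions are unknown.

\begin{theorem}\label{t:sparse}
\begin{enumerate}
\item[(1)] If $d\ge n^3$ and $s\log d\le n$, then, with constants depending only on $c_0$,
\[
R_{n,m}(\Pi_s,\M_s)\asymp\frac1{\sqrt n}+\frac{s\log d}{\sqrt{n(m+s\log d)}},\qquad 0\le m\le n.
\]
\item[(2)] If $d/n\to\infty$, then $\sqrt nR_{n,0}(\Pi_1,\M_1)\to\infty$.
\end{enumerate}
\end{theorem}

The unrestricted rate is $n^{-1/2}+s\log d/n$, and outcome independence replaces its second term by the square root of that term. The root-$n$ rate requires of the order of $(s\log d)^2$ revealed outcomes. By part (2), one confounder hidden among many more than $n$ covariates already rules out that rate for all outcome-independent methods.

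The loss is not confined to high dimensions. Fix $d$, let $X\in[0,1]^d$, and consider the random coefficient choice model \citep{IT98},
\[
\pi(x)=\pr(B_0+x^\top B>0),
\]
where $(B_0,B)$ has an unknown distribution. Such a score is a mixture of monotone single-index scores. Let $\Pi_{\rm rc}$ be the set of these functions with values in $[c_0,1-c_0]$. We place no restriction on $\mu_0$, and denote this choice by $\M_{\rm all}$. The only net needed for it is $\{0\}$, so separability plays no role.

\begin{theorem}\label{t:rc}
For $d\ge3$, with constants depending only on $c_0$ and $d$,
\[
n^{-(d+4)/(4d+4)}\lesssim R_{n,0}(\Pi_{\rm rc},\M_{\rm all})\lesssim n^{-(d+2)/(4d+6)},
\]
whereas $R_{n,m}(\Pi_{\rm rc},\M_{\rm all})\asymp n^{-1/2}$ for $m\ge n^{(2d+2)/(2d+3)}$.
\end{theorem}

The lower bound is $n^{-7/16}$ for $d=3$, and both exponents tend to $1/4$ as $d$ grows. Both classes are convex. The near-optimality of linear estimators for conditional risk therefore does not extend to unconditional risk under a propensity score model.

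\section{Discussion}

Our results give a precise form to the suggestion of \cite{LQ22} that the outcome regression cannot be ignored. If the outcome class has a finite entropy integral, it is enough to know the class and balance it. If it is much larger, and also richer than the propensity class, knowing the class is not enough in general, and the weights must respond to observed outcomes. The lower bounds concern the final weights. They do not exclude an outcome-independent design followed by a nonlinear outcome adjustment; they show that some such step is needed.

Three limitations remain. The outcomes are bounded. The revealed units are fixed in advance, and choosing them from the covariates may help in some models. Finally, the estimators of Section \ref{s:est} use the entropy bounds and nets that can be exponentially large, so efficient computation and adaptation are separate problems.

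\appendix
\section{Supplementary material: proofs}

Constants depend only on $c_0$ unless stated otherwise. We write $A=A_{n,m}$, and $Z=O_j(z)$ means $(\e|Z|^j)^{1/j}\le Cz$.

\subsection{Preliminaries for the upper bounds}

Call the settings of Sections \ref{s:one} and \ref{s:two} Cases 1 and 2. Put $(H,t)=(H_\mu,n)$ in Case 1 and $(H,t)=(H_\pi,m)$ in Case 2. The definitions of $\delta$ and $\varepsilon$ give
\begin{equation}\label{eq:crit}
n\delta^2\ge1,\qquad H_\pi(2\delta)\le4n\delta^2,\qquad H_\mu(2\varepsilon)\le\max(1,4m\varepsilon^2).
\end{equation}

\begin{lemma}\label{l:area}
In both cases,
\[
A=\int_0^r\min[\gamma,\{H(u)/t\}^{1/2}]\,du,\qquad
A\le u_K\gamma\le2A,
\]
and $\sum_{k=0}^Ku_k\{H(u_k)/t\}^{1/2}\le8A$. In Case 2, also $\delta\le\varepsilon$ and $A\ge\delta^2(n/m)^{1/2}\ge\delta^2$.
\end{lemma}

\begin{proof}
By monotonicity, $H_\pi(a)\ge n\delta^2$ for $a<\delta$ and $H_\mu(b)\ge m\varepsilon^2$ for $b<\varepsilon$. On $(0,\delta)\times(0,\varepsilon)$, the only constraint in \eqref{eq:region} that can fail is therefore $na^2\le H_\mu(b)$ in Case 1, and $mb^2\le H_\pi(a)$ in Case 2. This gives the integral. In Case 2 we have $\varepsilon>\delta(n/m)^{1/2}$, so the integrand is at least $\delta(n/m)^{1/2}$.

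The bounds on $u_K\gamma$ follow from the minimality of $K$ and, when $K=0$, from $A\le r\gamma$. Next, $H(u_k)\le4t\gamma^2$ for $k\le K$. For $k=0$ this follows from \eqref{eq:crit}. For $1\le k\le K$ we have $u_k\gamma>A$, whereas $H(u_k)\ge t\gamma^2$ would force $A\ge u_k\gamma$. Hence the $k$th term of the sum is at most eight times the integral over $[u_k/4,u_k/2]$, and these intervals do not overlap.
\end{proof}

\emph{Sampling.} Given $Q$, the covariates of a fixed set $B$ of units are a sample without replacement from $X_1,\ldots,X_n$. Let $\phi$ be a bounded function of one observation $O_i=(X_i,D_i,Y_i)$, possibly chosen on the basis of $Q$. Maclaurin's inequality gives
\[
\e\Big[\exp\Big\{\sum_{i\in B}\phi(O_i)\Big\}\,\Big|\,Q\Big]
\le\Big[\int\e\{e^{\phi(O)}\mid X=x\}\,dQ(x)\Big]^{|B|}.
\]
Thus Chernoff bounds, including Bernstein's inequality, apply as for $|B|$ independent observations with covariate distribution $Q$.

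\begin{lemma}\label{l:ls}
We have $\|\hat\pi-\pi\|_n=O_4(\delta)$. In Case 1, $\|\hat\mu-\mu_0\|_n=O_4(\varepsilon)$, and in Case 2, $\|\tilde\nu-\nu\|_n=O_4(\varepsilon)$.
\end{lemma}

\begin{proof}
Each estimator is a least squares fit $\hat f$ on a fixed set $B$, over a finite set $\N$ determined by $Q$. Let $f_0$ be the true function, and let $\ell_f$ be the loss of $f$ minus that of $f_0$. Under covariate distribution $Q$, the variable $\ell_f$ is bounded, its mean lies between $c_0\|f-f_0\|_n^2$ and $\|f-f_0\|_n^2$, and its second moment is at most $C\|f-f_0\|_n^2$. By Bernstein's inequality and a union bound, with conditional probability at least $1-2e^{-z}$, every average $\Pn_B\ell_f$ is within half of its mean, plus $C(\log|\N|+z)/|B|$, of that mean. On this event,
\[
\|\hat f-f_0\|_n^2\le C\Big(\min_{f\in\N}\|f-f_0\|_n^2+\frac{\log|\N|+z}{|B|}\Big).
\]
Now use \eqref{eq:crit}. For $\hat\mu$, the claim is trivial if $2\varepsilon\ge1$, and otherwise $m\varepsilon^2\ge1$. For $\tilde\nu$, the approximation error is at most $2\delta+2\varepsilon\le4\varepsilon$, while $\log|\N|\le8m\varepsilon^2$, $m\varepsilon^2\ge1$ and $|S_0|\ge m/3$.
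\end{proof}

\emph{Chaining.} For $f\in\mathcal C$, choose $f_k\in\N_k$ within $u_k$ of $f$. For any $\hat f\in\N_0$, telescoping gives
\begin{equation}\label{eq:chain}
f-\hat f=\theta g_0+\sum_{k=1}^Kg_k+\rho,\qquad g_k\in\G_k,\qquad 0\le\theta\le1+\frac{\|f-\hat f\|_n}{u_0}.
\end{equation}
The remainder $\rho=f-f_K$ depends only on $f$ and $Q$, and $\|\rho\|_n\le u_K$. Also $\log|\G_k|\le3H(u_k)$.

\subsection{Proofs of Theorem \ref{t:upper} and Theorem \ref{t:main}(1)}

\emph{Step 1: the balancing programs.} Let $(\hat z,\tilde z,z^\circ)$ denote $(\hat w,\hat\omega,\omega)$ in Case 1 and $(\hat v,\tilde\nu,\nu)$ in Case 2. We first show that $I(z^\circ)=O_4(A)$. By Lemma \ref{l:area}, it suffices to show that the $k$th maximum in $I(z^\circ)$ is $O_4[u_k\{H(u_k)/t\}^{1/2}]$.

In Case 1, the $\xi_i$ are independent, bounded and centered given the covariates. Hence $\Pn_n(\xi g)$ is sub-Gaussian with variance proxy $Cu_k^2/n$, and a union bound proves the claim.

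In Case 2, let $c_k=u_k\{m/H(u_k)\}^{1/2}$, and write
\begin{align*}
\Pn_S(\nu g)-\Pn_{S_0}(V[g]_k)
={}&\Pn_S\{\nu(g-[g]_k)\}+(\Pn_S-\Pn_n)(\nu[g]_k)\\
&-\{\Pn_{S_0}(V[g]_k)-\Pn_n(\nu[g]_k)\}.
\end{align*}
The first term is at most $2\|g\|_n^2/c_k$ in absolute value, since $|S|\ge n/2$. Both $S$ and $S_0$ have at least $m/3$ units. By Bernstein's inequality, the maxima of the other two terms over $\G_k$ are
\[
O_4[u_k\{H(u_k)/m\}^{1/2}+c_kH(u_k)/m].
\]
All three bounds have the required order.

The vector $z^\circ$ is feasible, so optimality and the triangle inequality give
\[
I(\hat z)+u_K\|\hat z-z^\circ\|_n\le I(z^\circ)+2u_K\|\tilde z-z^\circ\|_n.
\]
By Lemma \ref{l:ls}, $\|\tilde z-z^\circ\|_n=O_4(\gamma)$. Since $A\le u_K\gamma\le2A$, we obtain
\begin{equation}\label{eq:basic}
I(\hat z)=O_4(A),\qquad\|\hat z-z^\circ\|_n=O_4(\gamma).
\end{equation}

\emph{Step 2: Case 1.} Put $\hat\xi=D-(1-D)\hat w$. Then
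\[
T-T^\circ=\Pn_n\{(\omega-\hat w)(1-D)(Y-\mu_0)\}+\Pn_n\{\hat\xi(\mu_0-\hat\mu)\}.
\]
The weights $\hat w$ depend on no outcome. Conditioning on all covariates and treatments shows that the first term is $O_2(\delta n^{-1/2})$. Apply \eqref{eq:chain} to $\mu_0-\hat\mu$; here $\theta=O_4(1)$ by Lemma \ref{l:ls}. The second term is then bounded in absolute value by
\[
(1+\theta)I(\hat w)+u_K\|\hat w-\omega\|_n+|\Pn_n(\xi\rho)|.
\]
The first two summands are $O_2(A)$ by \eqref{eq:basic}. The last is $O_2(u_Kn^{-1/2})$, and $u_Kn^{-1/2}\le u_K\delta\le2A$.

\emph{Step 3: Case 2.} Since $T^\circ=\Pn_S\{DY-\omega V-\nu(D-\pi)/(1-\pi)^2\}$, we have $T^\circ-T=E_1+\cdots+E_5$, where
\begin{align*}
E_1&=\Pn_S\{(\hat v-\nu)(D-\pi)/(1-\pi)^2\},\\
E_2&=\Pn_S\{(\hat\omega-\omega)(V-\nu)\},\\
E_3&=\Pn_S[\hat v(D-\pi)\{(1-\hat\pi)^{-2}-(1-\pi)^{-2}\}],\\
E_4&=\Pn_S[\hat v\{(\pi-\hat\pi)(1-\hat\pi)^{-2}-(\omega-\hat\omega)\}],\\
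E_5&=\Pn_S\{(\hat v-\nu)(\omega-\hat\omega)\}.
\end{align*}
Condition on all covariates and on the observations in $S_0$. This fixes $\hat v$, so $E_1=O_2(\varepsilon n^{-1/2})$ by \eqref{eq:basic}.

If $\hat\pi$ is replaced by a fixed element $f$ of its net, then $E_2$ and $E_3$ are conditionally centered and sub-Gaussian with variance proxy $C\|f-\pi\|_n^2/n$. The net has at most $\exp(4n\delta^2)$ elements, so a union bound gives
\[
|E_2|+|E_3|\le\|\hat\pi-\pi\|_n\,O_4(\delta)=O_2(\delta^2).
\]
Because $\omega-\hat\omega=(\pi-\hat\pi)/\{(1-\pi)(1-\hat\pi)\}$, we also have $|E_4|\le C\|\hat\pi-\pi\|_n^2=O_2(\delta^2)$. Recall that $\delta^2\le A$.

Finally, apply \eqref{eq:chain} to $c_0^2(\omega-\hat\omega)$, again with $\theta=O_4(1)$. The quantity $\Pn_S\{(\hat v-\nu)g\}$ is the difference between the discrepancies in \eqref{eq:prog2} at $\hat v$ and at $\nu$. Therefore
\[
c_0^2|E_5|\le(1+\theta)\{I(\hat v)+I(\nu)\}+2u_K\|\hat v-\nu\|_n=O_2(A).
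\]

\emph{Step 4: conclusion.} The variable $T^\circ$ is an average of at least $n/2$ independent bounded variables with mean $\eta\tau$, and
\[
|\hat\tau-\tau|\le(2/c_0)(|T-\eta\tau|+2|\Pn_SD-\eta|).
\]
This proves Theorem \ref{t:upper}(1) and Theorem \ref{t:main}(1).

For Theorem \ref{t:upper}(2), finiteness of $H_\pi$ gives $\delta\to0$. Along any subsequence in Case 2, Lemma \ref{l:area} gives $\sqrt nA\ge m^{-1/2}$, so $m\to\infty$ and $\varepsilon\to0$. Thus $\gamma\to0$, $|S|/n\to1$, and
\[
\hat\tau-\tau=\eta^{-1}\Pn_S\{\xi(Y-\mu_0)-\tau D\}+o_p(n^{-1/2}).
\]
The central limit theorem completes the proof. \qed

\subsection{Proof of Proposition \ref{p:donsker}}

Let $G$ be the symmetric convex hull of $\M\cup\{1\}$, and let $h=n^{-1/4}$. For large $n$, every $w$ with $\max_i|w_i-\omega(X_i)|\le h$ is feasible. By the minimax theorem, the minimum of $I^*$ over these $w$ is
\[
J=\sup_{g\in G}\big[\Pn_n(\xi g)-h\Pn_n\{(1-D)|g|\}\big].
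\]
We have $\Pn_n\{(1-D)|g|\}\ge c_0\|g\|_n^2-|\Pn_n\{(D-\pi)|g|\}|$. By symmetrization, contraction and Dudley's bound, the expected supremum of the last term is $O(n^{-1/2})$.

Fix $u\in(0,1)$, and let $\Lambda$ be the orthogonal projection in $\mathbb R^n$ onto the span of the constant vector and a $u$-net of $\M$. For $g\in G$,
\[
\Pn_n(\xi g)\le\|\Lambda\xi\|_n\|g\|_n+\sup_{f\in\M}|\Pn_n\{\xi(f-\Lambda f)\}|.
\]
Here $\e\|\Lambda\xi\|_n^2\le Ce^{H_\mu(u)}/n$. The vectors $f-\Lambda f$ have norm at most $u$, and their covering numbers do not exceed those of $\M$. Maximizing over $\|g\|_n$ and applying Dudley's bound again, we get
\[
\sqrt n\,\e J\le\frac{Ce^{H_\mu(u)}}{h\sqrt n}+C\int_0^uH_\mu^{1/2}+O(h).
\]
Letting $n\to\infty$ and then $u\to0$ gives $J=o_p(n^{-1/2})$.

By optimality,
\[
I^*(\hat w)+n^{-1/2}\|\hat w-\hat\omega\|_n\le J+n^{-1/2}(h+\|\hat\omega-\omega\|_n)=o_p(n^{-1/2}).
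\]
Hence $I^*(\hat w)=o_p(n^{-1/2})$ and $\|\hat w-\omega\|_n=o_p(1)$. The first display of Step 2, with $\hat\mu=0$, yields $T-T^\circ=o_p(n^{-1/2})$. We conclude as in Step 4. \qed

\subsection{A lower bound for $\mathcal T_m$}

Fix a distribution of $X$, with inner product $\langle\cdot,\cdot\rangle$. For functions $f$ and $g$ bounded by $1/2$, let $P_{f,g}$ be the unconfounded distribution with
\[
\pi=\frac{1+f}2,\qquad Y(1)=0,\qquad Y(0)\in\{-1,1\},\qquad\mu_0=\frac g{1-f}.
\]
Write $P_0=P_{0,0}$. If $\e f(X)=0$, then $\eta=1/2$ and
\begin{equation}\label{eq:tau}
\tau(P_{f,g})=-\e g(X)-2\,\e\frac{f(X)g(X)}{1-f(X)}.
\end{equation}

\begin{lemma}\label{l:lower}
Let $(f,g)$ be drawn from a finitely supported prior, and let $(f',g')$ be an independent copy. Put $F=\langle f,f'\rangle$, $G=\langle g,g'\rangle/2$ and
\[
\kappa=\e\big[(1+F+G)^m\{(1+F)^{n-m}+(n-m)G(1+F)^{n-m-1}\}\big].
\]
If $\hat\tau\in\mathcal T_m$ has root mean square error at most $R$ under $P_0$ and under every $P_{f,g}$ in the support of the prior, then
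\[
R\ge\frac{|\e\,\tau(P_{f,g})|}{1+\sqrt\kappa}.
\]
\end{lemma}

\begin{proof}
The likelihood ratio with respect to $P_0$ is $\prod_{i=1}^n(\ell_i+q_i)$, where $\ell_i=1+(2D_i-1)f(X_i)$ and $q_i=Y_ig(X_i)$. Under $P_0$, the outcomes $Y_i$, $i>m$, are independent and centered given the variables on which the weights in \eqref{eq:class} depend. Expand the product over $i>m$. Every term with two or more factors $q_i$ is orthogonal to $\hat\tau$. Hence $\e_{f,g}\hat\tau=\e_0(\hat\tau L_{f,g})$, where
\[
L_{f,g}=\prod_{i\le m}(\ell_i+q_i)\Big(\prod_{i>m}\ell_i+\sum_{i>m}q_i\prod_{j>m,\,j\ne i}\ell_j\Big).
\]
We have $\e_0(\ell_i\ell_i')=1+F$, $\e_0(q_iq_i')=G$ and $\e_0(\ell_iq_i')=0$. The prior mean of $L_{f,g}$ therefore has second moment $\kappa$ under $P_0$.

Since $\tau(P_0)=0$, we have $\e_0\hat\tau^2\le R^2$. By the Cauchy--Schwarz inequality, the prior mean of $\e_{f,g}\hat\tau$ is at most $R\sqrt\kappa$ in absolute value. It is also within $R$ of $\e\,\tau(P_{f,g})$.
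\end{proof}

All the classes used below contain $\pi=1/2$ and $\mu_0=0$. Comparing $Y(1)\in\{-1,1\}$ with means $0$ and $n^{-1/2}$ gives $R_{n,m}\ge cn^{-1/2}$ by Le Cam's two-point bound. It remains in each case to obtain the other term.

\subsection{Proof of Theorem \ref{t:main}(2)}

\emph{Step 1: amplitudes.} With $\sup\emptyset=0$, define
\[
\alpha_k=\sup\{a\in(0,1):H_\pi(a)\ge4^k\},\qquad
\beta_k=\sup\{b\in(0,1):H_\mu(b)\ge4^k\}.
\]
Put $\bar a_k=2^kn^{-1/2}$ and $\bar b_k=2^km^{-1/2}$, with $\bar b_k=\infty$ if $m=0$. Let $k_0$ be the smallest integer with $4^{k_0}\ge4\log n$.

The part of $\mathcal A_{n,m}$ where $\max(na^2,mb^2)<4^{k_0}$ has area at most $e_{n,m}$. Consider a point of $\mathcal A_{n,m}$ at which this maximum lies in $[4^k,4^{k+1})$ and equals $na^2$. Then
\[
\bar a_k\le a<2\bar a_k,\qquad \bar a_k\le\alpha_k,\qquad b\le2\min(\beta_k,\bar b_k).
\]
The case in which the maximum equals $mb^2$ is symmetric. Thus $A-e_{n,m}\le2(\Sigma_1+\Sigma_2)$, where
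\[
\Sigma_1=\sum_{k\ge k_0:\,\bar a_k\le\alpha_k}\bar a_k\min(\beta_k,\bar b_k),\qquad
\Sigma_2=\sum_{k\ge k_0:\,\bar b_k\le\beta_k}\bar b_k\min(\alpha_k,\bar a_k).
\]
We may assume that one of these sums is positive. For a small constant $c$, we construct nonnegative numbers $a_k,b_k$, $k_0\le k\le k_1$, such that
\begin{gather}
a_k\le c\bar a_k,\quad b_k\le c\bar b_k,\quad
\sum_{l\ge k}a_l\le2c\alpha_k,\quad\sum_{l\ge k}b_l\le2c\beta_k,\label{eq:amp}\\
\sum_ka_kb_k\ge c^2\max(\Sigma_1,\Sigma_2)/2.\label{eq:gain}
\end{gather}
These requirements are symmetric, so suppose that $\Sigma_1\ge\Sigma_2$. The indices in $\Sigma_1$ form a finite interval $k_0,\ldots,k_1$. On it, put $z_k=\min(\beta_k,\bar b_k)$, let $z_{k_1+1}=0$, and take
\[
a_k=c\bar a_k,\qquad b_k=c(z_k-z_{k+1})_+.
\]
Then $\sum_{l\ge k}a_l\le2c\bar a_{k_1}\le2c\alpha_k$. As $\bar b_k$ is nondecreasing, $b_k\le c(\beta_k-\beta_{k+1})$ for $k<k_1$, and $b_{k_1}\le c\beta_{k_1}$. This proves \eqref{eq:amp}. Summation by parts gives $\sum_k\bar a_k(z_k-z_{k+1})\ge\Sigma_1/2$, which proves \eqref{eq:gain}.

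\emph{Step 2: the classes.} Let $X$ be uniform on $[0,1]$, and let $N_k=\lfloor\exp(4^k/2)\rfloor$. Use distinct binary digits of $X$ to define independent random signs $h_{k,j}(X)$ for $k\ge1$ and $j\le N_k$. Under the prior, the indices $j_k$ are independent and uniform on $\{1,\ldots,N_k\}$. With $h_k=h_{k,j_k}$, set
\[
1-f=\prod_k(1-a_kh_k),\qquad
g=\sum_kb_kh_k\prod_{l\ne k}(1-a_lh_l),
\]
so that
\[
\mu_0=\sum_k\frac{b_kh_k}{1-a_kh_k}.
\]
For small $c$, we have $|f|\le\min(1/2,1-2c_0)$ and $|g|\le1/2$. Let $\Pi$ consist of all the functions $(1+f)/2$ and the constant $1/2$. Let $\M$ consist of all the functions $\mu_0$ and the constant $0$.

To check Assumption \ref{a:entropy}, fix $u\in(0,1)$. Let $k$ be the first index with $\alpha_k\le u$, or $k_1+1$ if there is none. Deleting the factors with $l\ge k$ changes $\pi$ uniformly by at most $C\sum_{l\ge k}a_l$, which is at most $u$ for small $c$. If $k=k_0$, the constant $1/2$ is therefore a $u$-net. Otherwise we obtain a $u$-net of log-cardinality at most
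\[
\log\Big(1+\prod_{l<k}N_l\Big)\le\log2+\tfrac23\,4^{k-1}\le4^{k-1}\le H_\pi(u),
\]
because $\alpha_{k-1}>u$. The same argument, with $\beta_k$ and deleted summands, applies to $\M$.

\emph{Step 3: the risk.} We have $\e f(X)=\e g(X)=0$ and $fg/(1-f)=\mu_0-g$. By \eqref{eq:tau}, for every choice of indices,
\[
|\tau(P_{f,g})|=2\,\e\mu_0(X)=2\sum_k\frac{a_kb_k}{1-a_k^2}\ge\frac{c^2}4(A-e_{n,m}).
\]
For two independent draws from the prior, let $\K=\{k:j_k=j_k'\}$. Independence of the signs gives
\begin{align*}
F&=\prod_{k\in\K}(1+a_k^2)-1,\\
2G&=\sum_{k\in\K}b_k^2\prod_{i\in\K\setminus\{k\}}(1+a_i^2)
+\sum_{\substack{k,l\in\K\\k\ne l}}a_kb_ka_lb_l\prod_{i\in\K\setminus\{k,l\}}(1+a_i^2).
\end{align*}
For small $c$, it follows that $0\le F\le2\sum_{k\in\K}a_k^2$ and $0\le G\le\sum_{k\in\K}b_k^2$. By \eqref{eq:amp}, $nF+mG\le\sum_{k\in\K}4^k/4$. Moreover $G\le1$, and $G=0$ when $\K$ is empty.

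Put $p_k=\exp(4^k/4)/N_k\le2\exp(-4^k/4)$. The choice of $k_0$ gives $\sum_kp_k\le3/n$. Summing over the possible sets $\K$, we find
\[
\kappa\le\prod_k(1+p_k)+n\Big\{\prod_k(1+p_k)-1\Big\}\le e+6.
\]
Lemma \ref{l:lower} completes the proof. \qed

\subsection{Proofs of Corollary \ref{c:power} and Remark \ref{r:fixed}}

Here constants may depend on the entropy bounds. We have $\delta\asymp n^{-1/(p+2)}$ and $n\delta^2\asymp L=n^{p/(p+2)}$.

If $q<2$, then $A_{n,m}\le n^{-1/2}\int_0^1H_\mu^{1/2}=O(n^{-1/2})$. If $q>2$, then $\mathcal A_{n,m}$ contains a rectangle with sides of order $\delta$ and $\min\{L^{-1/q},(L/m)^{1/2}\}$. Hence
\begin{equation}\label{eq:rect}
A_{n,m}\gtrsim n^{-1/2}\min(L^{1/2-1/q},Lm^{-1/2}),
\end{equation}
and $e_{n,m}=o(A_{n,m})$ uniformly in $m$. If $q=2$ and $m<\log^2n$, then Case 1 holds for large $n$ and $\varepsilon\gtrsim(\log n)^{-1/2}$. Lemma \ref{l:area} gives $A_{n,m}\asymp n^{-1/2}\log n$, which again dominates $e_{n,m}$. If $m\ge\log^2n$, then $e_{n,m}\le16n^{-1/2}$. The two bounds of Theorem \ref{t:main} thus agree in all cases.

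For (1), Lemma \ref{l:area} gives
\[
A_{n,0}\asymp\int_0^1\min(\delta,n^{-1/2}u^{-q/2})\,du,
\]
and the two terms in the minimum cross at $u\asymp L^{-1/q}$. For (2) with $p\le q$, we have $\varepsilon\asymp n^{-1/(q+2)}$ and
\[
A_{n,n}\asymp\int_0^\delta\min(\varepsilon,n^{-1/2}u^{-p/2})\,du,
\]
where the crossing is at $u\asymp(n\varepsilon^2)^{-1/p}$. The case $q<p$ is symmetric. Evaluating these integrals gives the stated rates. Part (3) follows from \eqref{eq:rect} and the bound $A_{n,m}\le\min(A_{n,0},\,m^{-1/2}\int_0^\delta H_\pi^{1/2})$.

For Remark \ref{r:fixed}, take the union over $n$ and $m$ of the classes constructed above. The functions $h_{k,j}$ and the tail bounds in \eqref{eq:amp} do not depend on $n$ or $m$. A $u$-net of the union is obtained by the same truncation, followed by discretizing the $O\{\log(e/u)\}$ remaining amplitudes. This adds $O\{\log^2(e/u)\}$ to the entropy. \qed

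\subsection{Proof of Theorem \ref{t:sparse}}

\emph{Upper bound.} Put $L=s\log d$. For each of at most $d^s$ supports, cover the unit sphere at Euclidean radius $u/(2\sqrt s)$. Replacing $\beta$ by its nearest center changes $\psi(x^\top\beta)$ by at most $u/2$. For a fixed direction, bounded monotone links have $L_2$ entropy at most $C/u$ under every distribution \citep[Theorem 2.7.5]{VW96}. Assumption \ref{a:entropy} therefore holds with
\[
H_\pi(u)=H_\mu(u)=C\{1/u+s\log(d/u)\},\qquad u<1.
\]
Every point of $\mathcal A_{n,m}$ satisfies $b<1/n$, or $na^2\le C/b$, or $\max(na^2,mb^2)\le CL$. Thus
\[
A_{n,m}\lesssim n^{-1/2}+(L/n)^{1/2}\min\{1,(L/m)^{1/2}\},
\]
and Theorem \ref{t:main}(1) applies.

\emph{Lower bound.} Let the coordinates of $X$ be independent random signs. Form $s$ disjoint blocks of $N=\lfloor d/s\rfloor$ coordinates, and draw one coordinate uniformly from each. Let $Z$ be the sum of the chosen coordinates divided by $\sqrt s$. Let $\varphi$ denote truncation to $[-1,1]$, and put
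\[
f=a\varphi(Z),\quad g=b\varphi(Z),\quad a=c(L/n)^{1/2},\quad b=c\min\{1,(L/m)^{1/2}\}.
\]
For small $c$, the resulting $\pi$ and $\mu_0$ lie in $\Pi_s$ and $\M_s$. Since $\varphi(z)^2\ge z^2-z^4/4$, we have $\e\varphi(Z)^2\ge1/4$. Then \eqref{eq:tau} gives $\tau(P_{f,g})\le-ab/3$.

For two draws, let $J$ be the number of blocks in which the choices agree, so that $J$ is binomial with parameters $s$ and $1/N$. Let $Z_*$ be the common part of $Z$ and $Z'$. The remaining parts are independent, identically distributed and symmetric. Averaging over them gives $\langle\varphi(Z),\varphi(Z')\rangle=\e\bar\varphi(Z_*)^2$ for an odd $1$-Lipschitz function $\bar\varphi$. This inner product therefore lies in $[0,J/s]$. With $\lambda=(na^2+mb^2)/s$, we obtain
\begin{equation}\label{eq:binom}
\kappa\le\e\{(1+nJ/s)e^{\lambda J}\}\le(1+ne^\lambda/N)(1+e^\lambda/N)^s.
\end{equation}
For small $c$, $e^\lambda\le d^{1/3}$. Also $s\le n$ and $N\ge d/(2n)\ge nd^{1/3}/2$. Hence $e^\lambda/N\le2/n$ and $\kappa\le3e^2$. Lemma \ref{l:lower} proves (1).

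For (2), take $s=1$, $m=0$, $b=c$ and $a=c\{n^{-1}\log\min(d/n,n)\}^{1/2}$. Then $e^\lambda/N\le1/n$, so $R_{n,0}\gtrsim a$ and $\sqrt n\,a\to\infty$. \qed

\subsection{Proof of Theorem \ref{t:rc}}

Constants may now depend on $d$.

\emph{Upper bounds.} Indicators of halfspaces have $L_2(Q)$ covering numbers at most $Cu^{-2(d+1)}$, uniformly in $Q$. A bounded class with covering numbers at most $Cu^{-v}$ has a closed convex hull of entropy at most $C'u^{-2v/(v+2)}$ \citep[Theorems 2.6.4 and 2.6.9]{VW96}. Thus Corollary \ref{c:power} applies with $p=2(d+1)/(d+2)<2$ and $q=\infty$. Its parts (1) and (3) give the two upper bounds.

\emph{Lower bound.} We may assume that $n$ is large. We use the fact, exploited by \cite{Barron93}, that the convex hull of the halfspaces contains many orthogonal perturbations. Let $X$ be uniform on $[0,1]^d$, and let $\chi$ be $\sqrt2$ times the cosine function of period one. For a small constant $c$, put
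\[
s=\lfloor cn^{(d-2)/(2d+2)}\rfloor,\qquad k=\lceil(ns)^{1/d}\rceil,\qquad a=(s/n)^{1/2}.
\]
Then $a\asymp n^{-(d+4)/(4d+4)}$. The functions $\chi(j^\top x)$, $j\in\{1,\ldots,k\}^d$, are centered and orthonormal. Form $s$ disjoint blocks of $n$ frequencies. Draw a frequency $j_l$ uniformly from each block, together with an independent random sign $\sigma_l$. Set
\[
Z(x)=s^{-1/2}\sum_{l=1}^s\sigma_l\chi(j_l^\top x),\qquad f=aZ,\qquad g=\varphi(Z)/2.
\]

The function $f$ is a sum of $s$ smooth ridge functions. Their sup norms and total variations add up to at most $Csk/\sqrt n$, which is as small as we wish when $c$ is small. Write each ridge function as a constant plus an integral of halfspace indicators, and replace every indicator that has negative weight by that of the opposite halfspace. This represents $(1+f)/2$ as a constant close to $1/2$ plus a positive mixture of indicators of small total mass. The remaining mass can be assigned to the whole space and the empty set, so $(1+f)/2\in\Pi_{\rm rc}$.

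Averaging over both the prior and $X$, we have $\e g=0$, $\e Z^2=1$ and $\e Z^4\le6$. Since $z\varphi(z)\ge\max(0,z^2/2-z^4/16)$, formula \eqref{eq:tau} gives $|\e\,\tau(P_{f,g})|\ge a/12$.

For two draws, let $\K$ be the set of blocks in which the frequencies agree, and let $J=|\K|$. Then $F=n^{-1}\sum_{l\in\K}\sigma_l\sigma_l'$. Condition on all frequencies and on the signs in $\K$, which fixes $F$. Let $Z_*$ and $Z_*'$ be the parts of $Z$ and $Z'$ that come from $\K$. The other signs are independent and symmetric. Hence $\varphi\{Z(x)\}$ and $\varphi\{Z'(x)\}$ are conditionally independent, with means bounded in absolute value by $|Z_*(x)|$ and $|Z_*'(x)|$.

By the Cauchy--Schwarz inequality, the conditional mean of $G$ is at most $J/s$ in absolute value. Thus \eqref{eq:binom} holds for $m=0$ with $\lambda=1$ and $N=n$, and $\kappa\le(1+e)e^e$. Lemma \ref{l:lower} gives $R_{n,0}\gtrsim a$. \qed

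\end{document}
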